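\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\F{\mathbb F}\def\E{\mathbb E}\def\Ent{\mathbf H}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cV{\mathcal V}
\def\eps{\varepsilon}\def\Re{\operatorname{Re}}

\title{Multivariate Polynomial Differences:\\ Power Savings That Grow with the Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h\in\Z[x_1,\dots,x_\ell]$ have degree $k\ge2$ and Birch rank $r\ge2$. Under hypotheses weaker than those of Doyle and Rice, we show that a subset of $\{1,\dots,N\}$ with no nonzero difference in $h(\Z^\ell)$ has $O_h(N^{1-\sigma})$ elements, with $\sigma$ explicit. If $h$ has a simple zero over every $\Z_p$, then $\sigma\gg\min\{r,k\}/k^3$, and $\sigma\gg\min\{1,\log r/(k\log^2k)\}$ once $r\ge k^{C\log k}$. For forms of the latter rank that have a simple zero at all but a bounded number of primes, $\sigma\gg1/(k\log k)$. We show that this is best possible up to the factor $\log k$.
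\end{abstract}

\section{Introduction}

Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar} showed that a set of integers of positive density contains two elements that differ by a nonzero square. The squares may be replaced by the values of any nonzero polynomial with a zero modulo every integer. The quantitative problem is to estimate the following function.

\begin{definition}
If $S\subseteq\Z$, then $D(S,N)$ is the largest size of a set $A\subseteq\{1,\dots,N\}$ with no nonzero difference in $S$.
\end{definition}

Doyle and Rice \cite[Theorem 2.4]{DR} treated polynomials $h$ of degree $k\ge2$ in $\ell\ge2$ variables. Under a nonsingularity condition, which they call \emph{strongly Deligne}, they proved
\begin{equation}\label{DRbound}
D(h(\Z^\ell),N)\ll_h N\exp\big(-c_h(\log N)^{\mu}\big),
\end{equation}
with $\mu=1/2$ for $\ell\ge3$ and $\mu=1/((k-1)^2+1)$ for $\ell=2$. For all these polynomials we replace \eqref{DRbound} by an explicit power saving. The following case of Theorems \ref{allrank} and \ref{highrank} shows how the exponent grows with the number of variables.

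\begin{theorem}\label{intro}
Let $h\in\Z[x_1,\dots,x_\ell]$ have degree $k$, where $k,\ell\ge2$. Suppose that its top-degree part is smooth, and that for every prime $p$ some $z\in\Z_p^\ell$ has $h(z)=0$ and $\nabla h(z)\ne0$. Then
\[D(h(\Z^\ell),N)\ll_h N^{1-c\min\{\ell,k\}/k^3}.\]
If moreover $1\le A\le k/10$ and $\ell\ge k^{CA\log k}$, then $D(h(\Z^\ell),N)\ll_hN^{1-A/k}$.
\end{theorem}

In the statements of theorems, $c$ and $C$ are positive absolute constants. In the proofs, implied constants may depend on $h$ and on any fixed parameters, and $\eps>0$ is arbitrarily small and may change from line to line.

\subsection{Background}
In one variable, the qualitative theorem for general polynomials is due to Kamae and Mend\`es France \cite{KMF}. Green and Sawhney \cite{GS} obtained the bound $N\exp(-c\sqrt{\log N})$ for squares. Adajar et al.\ \cite{Ada} extended this to all admissible polynomials, with any exponent below $1/2$ on $\log N$.

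Two recent preprints of OpenAI \cite{OAI1,OAI2} give $N^{1-c_k}$ in one variable, with $c_k>0$ depending only on the degree. By restriction to a line, this covers multivariate polynomials with an integer zero. The exponents are very small: according to \cite{FLMMR}, the parameters of \cite{OAI2} give $c_3<(1201!)^{-48001}$.

Much larger savings are known in special cases, by the van der Corput method that Green \cite{Green} used for shifted primes. Fan, Lott, Magyar, Matolcsi and Ruzsa \cite{FLMMR} obtained $N^{59/60+\eps}$ for cubes. Their introduction also records a bound $N^{7/8+\eps}$ of Fan and Lott for $x^2+y^2$, and power savings of Kalogirou, Lott, Magyar and Singha Roy for sums of an even number of like odd powers. Fan and Lott \cite{FL} showed that this method cannot save a power for the squares.

At the other extreme, Birch's form of the circle method \cite{Birch} describes the values of $h$ directly when the rank exceeds $(k-1)2^k$. For the smooth Hasse principle, Diao and Wurzinger \cite{DW} have lowered this threshold to $2^{k+1}-3$. Our concern is the range between two variables and exponentially many.

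\subsection{Motivation}
We too use the van der Corput method. It calls for a weight on the values of $h$ whose Fourier transform has almost nonnegative real part. On the major arcs we use a truncated product of local weights, as in \cite{FLMMR}. Some of these are geometric weights on $p$-adic shells, an idea that \cite{FLMMR} traces to Matolcsi and Ruzsa. Others prescribe the distribution of $h$ modulo $p$, as the kernel of \cite{OAI2} does.

When there is no local obstacle, the minor arcs decide the exponent. Cancellation in one variable gives a saving of about $k^{-3}$, and Weyl differencing in all variables loses a factor $2^k$. We use the extra variables in two other ways. First, we apply Vinogradov's mean value theorem along parallel lines, and show that the restrictions of $h$ to these lines are too varied for many of them to have a large exponential sum. This gains a factor of order $\min\{r,k\}$. Second, when $r\ge k^{C\log k}$, an entropy argument shows that the restrictions of $h$ to parallel planes form a nearly dense set among all polynomials of their shape. A second moment then replaces the mean value theorem, and the remaining loss of a factor $k$ disappears.

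\subsection{Lower bounds}
If the top-degree part of $h$ is definite, a greedy choice gives $D(h(\Z^\ell),N)\gg N^{1-\ell/k}$. In particular, no argument that restricts $h$ to a single line on which it has degree $k$ can save more than $N^{1/k}$. Theorem \ref{intro} goes past that limit. A saving cannot grow like $\ell/k$ in general, however, because there are also $p$-adic obstructions. We exhibit these using Ruzsa's digit construction \cite{Ruz}.

\section{Main definitions and results}

Throughout, $h\in\Z[x_1,\dots,x_\ell]$ has degree $k\ge2$. As in \cite{DR}, $h^k$ denotes its homogeneous part of degree $k$.

\begin{definition}
The polynomial $h$ is \emph{intersective} if it has a zero in $\Z_p^\ell$ for every $p$. Its \emph{rank} $r$ is the codimension of $\{\nabla h^k=0\}$ in $\C^\ell$. If $r=\ell$, then $h^k$ is \emph{smooth} and $h$ is \emph{Deligne}.
\end{definition}

\begin{definition}
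Let $z\in\Z_p^\ell$ be a zero of $h$. Its \emph{tangent form} is the nonzero homogeneous part of $h(z+x)$ of least degree, and that degree is its \emph{multiplicity}. The zero is \emph{simple} if the multiplicity is $1$. It is \emph{full} if the multiplicity is prime to $p$ and the tangent form takes every value modulo $p$.

A prime $p$ is \emph{good} if $h$ has a simple zero in $\Z_p^\ell$, or if $r=2$ and $h$ has a full zero there. The other primes are \emph{bad}, and $s=s(h)$ is their number.
\end{definition}

For example, $s=0$ if $h$ is intersective and the hypersurface $h=0$ is nonsingular. The next proposition, proved in Section \ref{localsec}, compares our hypothesis with that of \eqref{DRbound}.

\begin{proposition}\label{finite}
If $r\ge3$, or if $h$ is strongly Deligne and $\ell\ge2$, then $s<\infty$.
\end{proposition}

\subsection{The case of arbitrary rank}
Put
\begin{equation}\label{params}
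m=\max\{1,\min\{r,\lfloor k/4\rfloor\}\},\qquad B=2+25s\log2k,\qquad
\eta=\begin{cases}1/2&\text{if }r=2,\\0&\text{if }r\ge3.\end{cases}
\end{equation}

\begin{theorem}\label{allrank}
If $h$ is intersective, $r\ge2$ and $s<\infty$, then
\[D(h(\Z^\ell),N)\ll_{h,\eps}N^{1-\sigma+\eps},\qquad
\sigma=\frac{m}{(1+\eta)k\big((k+1)^2+7kBm\big)}.\]
In particular $\sigma\ge ck^{-2}\min\{r/k,\,1/(1+s\log k)\}$.
\end{theorem}

For fixed $r\ge3$ and $s$, this exponent is asymptotic to $r/k^3$.

\subsection{The case of large rank}

\begin{theorem}\label{highrank}
Let $h$ be intersective, with $r\ge k^{C\log k}$. Then $D(h(\Z^\ell),N)\ll_hN^{1-\sigma}$ in each of the following cases.
\begin{enumerate}[(i)]
\item $s=0$ and $\sigma=\min\{1/10,\ c\log r/(k\log^2k)\}$.
\item $h$ is homogeneous and $\sigma=c/(k(1+s\log k))$.
\item $h$ is homogeneous, $k$ is odd and $\sigma=c/(k\log k)$.
\end{enumerate}
\end{theorem}

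The next theorem limits what can be true.

\begin{theorem}\label{lower}
\begin{enumerate}[(i)]
\item For each $K\ge1$ there are infinitely many $k$ with the following property. Whenever $5\le\ell\le k^{K\log k}$, some smooth form $h$ of degree $k$ in $\ell$ variables has $s(h)=1$ and $D(h(\Z^\ell),N)\gg_hN^{1-12K/k}$.
\item For every large $k$, some strongly Deligne $h$ of degree $k$ in $O(\log k)$ variables has $D(h(\Z^\ell),N)\gg_hN^{1-C(\log k)^4/k^2}$.
\end{enumerate}
\end{theorem}

\subsection{Summary of results}
\begin{itemize}
\item \textbf{What is covered.} Theorem \ref{allrank} saves a power for every polynomial in \eqref{DRbound}, and for every intersective polynomial of rank at least $3$. No rational zero is needed.

\item \textbf{What is sharp.} Consider smooth forms with at most one bad prime, in between $k^{C\log k}$ and $k^{K\log k}$ variables, where $K>C$ is fixed. The best saving valid for all of them is at least $c/(k\log k)$, and for infinitely many $k$ it is at most $12K/k$. Theorem \ref{lower}(ii) disproves the natural guess that a saving $k^{-1-o(1)}$ holds for every strongly Deligne polynomial.

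\item \textbf{What remains.} For Deligne polynomials with $s=0$ and $\ell\le k$, our saving falls short of the greedy limit $\ell/k$ by a factor of order $k^2$. Our exponents depend on $s$, except in Theorem \ref{highrank}(iii), whereas that of \cite{OAI2} depends only on $k$. Theorem \ref{highrank} omits inhomogeneous polynomials with a bad prime, and we do not treat $r=1$ or $s=\infty$.
\end{itemize}

\section{Preliminaries}

\subsection{The van der Corput criterion}
Write $e(y)=e^{2\pi iy}$ and $\widehat\nu(\alpha)=\sum_n\nu(n)e(n\alpha)$, and use $\E$ for averages. The following criterion goes back to \cite{KMF}.

\begin{lemma}\label{vdc}
Let $\nu$ be a real function supported on the nonzero elements of $S\cap[-N,N]$, and let $\delta>0$. If $\widehat\nu(0)\ge1/2$ and $\Re\widehat\nu\ge-\delta$ everywhere, then $D(S,N)\le4\delta N$.
\end{lemma}

\begin{proof}
If $A\subseteq\{1,\dots,N\}$ has no nonzero difference in $S$, then orthogonality gives
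\[0=\sum_{j\bmod2N}|\widehat{1_A}(j/2N)|^2\,\Re\widehat\nu(j/2N)\ge|A|^2/2-2\delta N|A|.\qedhere\]
\end{proof}

Let $\Sigma=\{z\in\C:|\operatorname{Im}z|\le\Re z\}$. This is a convex cone, and a product of two of its elements has nonnegative real part. We will place both the singular series and the singular integral in $\Sigma$. For the latter we use the probability measure $d\gamma(\tau)=(\pi\tau)^{-1/2}e^{-\tau}d\tau$ on $(0,\infty)$, which satisfies
\begin{equation}\label{gamma}
\int e(\lambda\tau)\,d\gamma(\tau)=(1-2\pi i\lambda)^{-1/2}\in\Sigma\qquad(\lambda\in\R).
\end{equation}

\subsection{Generic directions}
Let $\partial_u$ be the derivative in direction $u$. Given $u_1,\dots,u_n$, write $\partial^a=\partial_{u_1}^{a_1}\cdots\partial_{u_n}^{a_n}$ and $|a|=\sum a_i$. ``Generic'' means outside a proper algebraic subset, so finitely many generic conditions can be met by integer vectors.

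\begin{lemma}\label{generic}
The following hold for generic $u_1,u_2,\dots,v\in\C^\ell$.
\begin{enumerate}[(a)]
\item If $t\le r$, the form $h^k(w_1u_1+\dots+w_tu_t)$ is smooth.
\item If $\binom{k+n-2}{n-1}\le r$, the linear forms $\partial^ah^k$ with $|a|=k-1$ are linearly independent.
\item If $m\le\min\{r,k-1\}$, the Jacobian matrix of $(\partial_v^{k-i}h^k)_{1\le i\le m}$ has an $m\times m$ minor that is not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Bertini's theorem. For the others, recall that an algebraic cone meeting a linear subspace in codimension $r$ has codimension at least $r$.

(b) For $\lambda\ne0$, consider the cone of $(u_1,\dots,u_n)$ with $\sum_a\lambda_a\partial^ah^k=0$. Choose $b\in\C^n$ with $\sum\lambda_ab^a\ne0$. On the subspace $u_i=b_iy$ the equations become $\nabla h^k(y)=0$, so the cone has codimension at least $r$. Since $\lambda$ ranges over a projective space of dimension less than $r$, the union of these cones has positive codimension.

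(c) Put $\Lambda_i(v,x)=\nabla\partial_v^{k-i}h^k(x)$. Restriction to $v=x$ shows that the cone $\Lambda_i=0$ has codimension at least $r$. Hence for generic $v$ each set $\{x:\Lambda_i(v,x)=0\}$ has dimension at most $\ell-r$, and the constant vector $\Lambda_1$ is nonzero. If $\lambda\neq0$ has last nonzero entry $\lambda_i$, the equations $\sum_j\lambda_j\Lambda_j(v,x)=0$ have top-degree part $\lambda_i\Lambda_i(v,x)$. Their solution set therefore has dimension at most $\ell-r$. So the gradients are dependent only on a set of dimension at most $\ell-r+m-1<\ell$.
\end{proof}

\subsection{Local weights}\label{localsec}
For $\xi\in\Q_p$ let $e_p(\xi)=e(\{\xi\}_p)$, so that $e(\xi)=\prod_pe_p(\xi)$ for $\xi\in\Q$. Haar measure on $\Z_p^\ell$ has mass $1$. We use Hensel's lemma in this form: if $f$ has coefficients in $\Z_p$ and $v_p(\nabla f(z))=g<j$, then $f$ maps the uniform measure on $z+p^j\Z_p^\ell$ to the uniform measure on $f(z)+p^{j+g}\Z_p$.

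\begin{lemma}\label{largep}
Let $f\in\Z[x_1,\dots,x_\ell]$ have degree $k$ and rank $r\ge2$. For $p>p_0$ there are a set $Z=-Z\subseteq\F_p$ of size $O(1)$, empty if $r\ge3$, and a function $\varrho_p:\Z_p^\ell\to[0,2]$ of period $p$, such that:
\begin{enumerate}[(a)]
\item $f$ maps $\varrho_p\,dx$ to Haar measure restricted to $\{y\in\Z_p:y\bmod p\notin Z\}$;
\item $\|\varrho_p-1\|_1\ll p^{(1-r)/2}$;
\item $\int e_p(\xi f(x))\,dx\ll p^{-r/2}$ for $\xi\notin\Z_p$.
\end{enumerate}
Here $p_0$ and the implied constants depend only on $f^k$.
\end{lemma}

\begin{proof}
By Lemma \ref{generic}(a), for large $p$ we can partition $\F_p^\ell$ into parallel $r$-planes on which the top-degree part of $f$ is smooth. On each plane $f$ has at most $(k-1)^r$ critical points, by B\'ezout's theorem. Deligne's theorem \cite[Th\'eor\`eme 8.4]{Del} bounds the sum of $e(af/p)$ over the plane by $(k-1)^rp^{r/2}$ when $p\nmid a$. This gives (c), because only classes that are critical modulo $p$ contribute when $v_p(\xi)\le-2$.

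Let $p^{\ell-1}n(y)$ count the noncritical $x\in\F_p^\ell$ with $f(x)=y$. Every Fourier coefficient of $n-1$ is $O(p^{-r/2})$, so
\begin{equation}\label{parseval}
\E_{y\in\F_p}(n(y)-1)^2\ll p^{1-r}.
\end{equation}
Thus $Z=\{y:\min(n(y),n(-y))<1/2\}$ has $O(p^{2-r})$ elements. Put $\varrho_p(x)=1/n(f(x))$ if $x$ is noncritical modulo $p$ and $f(x)\notin Z$, and $\varrho_p(x)=0$ otherwise. Hensel's lemma gives (a). Finally $\|\varrho_p-1\|_1\le\E|n-1|+|Z|/p+O(p^{-r})$, which gives (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
If $r\ge3$, then $n(0)>0$ for large $p$, and Hensel's lemma gives a simple zero. Now let $h$ be strongly Deligne with $\ell=2$. Taking $d=p$ in \cite[Definition 2.3]{DR} shows that, for large $p$, some zero has a tangent form that is nonzero and smooth modulo $p$. If this form is not linear, the proof of \eqref{parseval} shows that it omits $O_k(1)$ residues. The omitted set is a union of cosets of $(\F_p^\times)^\mu$, where $\mu\le k$ is the multiplicity. So it is empty for large $p$, and the zero is full.
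\end{proof}

At a bad prime we cannot always make the local factor positive, so we make its argument small.

\begin{lemma}\label{sector}
Let $2\le\mu\le k$, $b\in\Z_p\setminus\{0\}$, $B\ge25\log2k$ and $\rho=p^{-2/B}$. Put $\zeta(\xi)=\E_{y\in\Z_p^\times}e_p(\xi by^\mu)$. Then $\zeta(\xi)=0$ if $v_p(\xi b)<-2\mu$, and for all $\xi$,
\[\Big|\arg\sum_{i\ge0}(1-\rho)\rho^i\zeta(p^{2\mu i}\xi)\Big|\le\frac{6\pi\log2k}{B}.\]
If $\mu$ is odd, the sum is positive.
\end{lemma}

\begin{proof}
The first claim holds because $(\Z_p^\times)^\mu\supseteq1+p^2\mu\Z_p$ and $v_p(\mu)+2\le2\mu$. If $\xi b\in\Z_p$, the sum is $1$. Otherwise let $i$ be the last index with $p^{2\mu i}\xi b\notin\Z_p$. The earlier terms vanish, so the sum is
\[\rho^{i+1}(1+z),\qquad z=(p^{2/B}-1)\zeta(p^{2\mu i}\xi).\]
Now $p^{2/B}-1\le(2/B)p^{2/B}\log p$. For $p\le(2k)^4$ we use $|\zeta|\le1$. For larger $p$, this value of $\zeta$ is zero or a normalized Gauss sum, so it has modulus at most $2k/\sqrt p\le p^{-1/4}$. In both cases $|z|\le12\log(2k)/B<1$, and $|\arg(1+z)|\le\frac\pi2|z|$. If $\mu$ is odd, then $\zeta$ is real.
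\end{proof}

With $B$ as in \eqref{params}, a product of $s$ such sums lies in $\Sigma$.

\subsection{Statement of the exponential sum estimate}
The minor arcs in Theorem \ref{allrank} are handled by the following estimate, proved in Section \ref{expsec}.

\begin{theorem}\label{weyl}
Let $r\ge2$ and let $m$ be as in \eqref{params}. Suppose that $0<\theta\le1$, $w>0$, $\kappa\ge0$ and
\begin{equation}\label{cond}
(k+1)^2w\le m\big(\theta-2k(w+\kappa)\big).
\end{equation}
If no $1\le q\le Y^\theta$ has $\|q\alpha\|\le Y^{\theta-k}$, then for all $d\le Y^\kappa$ and $b\in\Z^\ell$,
\[\sum_{\substack{x\in[1,Y]^\ell\\x\equiv b\bmod d}}e(\alpha h(x))\ll(Y/d)^\ell\,Y^{-w+\eps}.\]
\end{theorem}

\section{Proof of Theorem \ref{allrank}}

\subsection{The weight at each prime}
For a function $\phi$ on $\Z_p^\ell$ write $\widetilde\phi(\xi)=\int\phi(x)e_p(\xi h(x))\,dx$.

\begin{lemma}\label{pieces}
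There are probability densities $\phi_p=\sum_{j\ge0}\phi_{p,j}$ on $\Z_p^\ell$, with $\phi_{p,0}=1$, and constants $K$ and $K_p$, with $K_p=1$ for large $p$, such that:
\begin{enumerate}[(a)]
\item for $j\ge1$, the function $\phi_{p,j}$ is real, has mean zero, and is periodic modulo a power of $p$ not exceeding $K_pp^{Bj}$;
\item $\|\phi_{p,j}\|_1\le Kp^{(\eta-1)j}$ and $|\widetilde\phi_{p,j}|\le Kp^{-j}$;
\item $\prod_p\widetilde\phi_p(\xi)\in\Sigma$ for every $\xi\in\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We make $\widetilde\phi_p\ge0$ at every good prime, and use Lemma \ref{sector} at the bad ones. This gives (c).

We first attach a density to a full zero $z$, with tangent form $g$ of degree $\mu$. For each $y\in\F_p^\times$ choose $u_y$ with $g(u_y)\equiv y$. By Euler's identity $\nabla g(u_y)\not\equiv0\pmod p$. For $i\ge1$ let $\pi_i$ be the average over $y$ of the uniform densities on $z+p^i(u_y+p\Z_p^\ell)$. It has period $p^{i+1}\le p^{Bi}$, and $h$ maps it to the uniform measure on $p^{\mu i}\Z_p^\times$. Hence $\widetilde\pi_i(\xi)$ is $1$, $-1/(p-1)$ or $0$, according as $v_p(\xi)+\mu i$ is nonnegative, equal to $-1$, or smaller. It follows that
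\[\pi_*=\sum_{i\ge1}a_i\pi_i,\qquad a_i=(p-1)p^{-i},\]
has $\widetilde\pi_*\ge0$ everywhere, and $\widetilde\pi_*=1$ on $p^{-1}\Z_p$.

\emph{Large primes, $r\ge3$.} Apply Lemma \ref{largep} to $h$. Take $\phi_p=\varrho_p$ and $\phi_{p,1}=\varrho_p-1$, with no further terms. Then $\widetilde\phi_p=1_{\Z_p}$.

\emph{Large primes, $r=2$.} Here $h$ is squarefree. By \cite[Lemma 5.3]{DR}, if $p$ is large and $h$ has a simple zero in $\Z_p^\ell$, then it has a nonsingular zero modulo $p$, which lifts to a full zero. As $s<\infty$, every large prime therefore has a full zero. Put $\delta_p=|Z|/p$ and $\phi_p=\varrho_p+\delta_p\pi_*$. For $p\nmid a$,
\[\widetilde\phi_p(a/p)=\frac1p\sum_{y\in Z}\big(1-\cos(2\pi ay/p)\big)\ge0.\]
At higher denominators $\widetilde\varrho_p$ vanishes, so $\widetilde\phi_p\ge0$ there too. Let $\phi_{p,j}=\delta_pa_j(\pi_j-1)$ for $j\ge2$, and
\[\phi_{p,1}=\varrho_p-(1-\delta_p)+\delta_pa_1(\pi_1-1).\]
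Lemma \ref{largep} gives (b).

\emph{The remaining good primes.} These are finite in number, so constants may depend on $p$. If there is a simple zero, let $\phi_p$ be uniform on a small ball around it, and put $\phi_{p,1}=\phi_p-1$. The image measure is uniform on a subgroup, so $\widetilde\phi_p\ge0$. Otherwise take $\phi_p=\pi_*$ and $\phi_{p,j}=a_j(\pi_j-1)$.

\emph{Bad primes.} Take any zero $z$, with tangent form $g$ of degree $\mu$, and any $u\in\Z_p^\ell$ with $g(u)\ne0$. Then $\nabla g(u)\ne0$. Fix a large $n$ and then a large $i_0$. Let $\pi'_i$ be the density of
\[z+p^{i_0+2i}(yu+p^nx),\qquad y\in\Z_p^\times\text{ and }x\in\Z_p^\ell\text{ uniform}.\]
We have $p^{-\mu j}h(z+p^jx)\equiv g(x)\pmod{p^j}$ as polynomials, and $(\Z_p^\times)^\mu$ is open. By Hensel's lemma, $h$ maps $\pi'_i$ to the law of $p^{2\mu i}by^\mu$, where $b=p^{\mu i_0}g(u)$. With $\rho=p^{-2/B}$, take
\[\phi_p=\sum_{i\ge0}(1-\rho)\rho^i\pi_i',\qquad
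\phi_{p,j}=\sum_{(j-1)B\le2i<jB}(1-\rho)\rho^i(\pi'_i-1).\]
Then (a) holds and $\|\phi_{p,j}\|_1\le2p^{1-j}$. Moreover $\widetilde\phi_p$ is the sum in Lemma \ref{sector}.
\end{proof}

\subsection{The global weight}
Put
\[w=\frac m{(k+1)^2+7kBm},\qquad\kappa=2Bw,\qquad\theta=1-(B+4)w.\]
Since $B+4+2k(2B+1)\le7kB$, condition \eqref{cond} holds. Let $X=N^{1/k}/\log N$ and $R=X^{w/(1+\eta)}$, and define on $\Z^\ell$
\[\Omega=\sum_{d\le R}\Omega_d,\qquad\Omega_d=\prod_{p^j\|d}\phi_{p,j}.\]
By Lemma \ref{pieces}, $\Omega_d$ has a period $d^*\ll X^{Bw}$, and
\begin{equation}\label{mass}
\sum_{d\le R}\|\Omega_d\|_1\ll R^{\eta+\eps}.
\end{equation}
For $\tau\in I=[X^{-2w},\log X]$ let $Y_\tau=X\tau^{1/k}$. Then $Y_\tau\ge X^{1-w}$ and $d^*\le Y_\tau^\kappa$ for large $N$. Set $\nu(0)=0$ and
\[\nu(n)=\int_IY_\tau^{-\ell}\sum_{\substack{x\in[1,Y_\tau]^\ell\\h(x)=n}}\Omega(x)\,d\gamma(\tau)\qquad(n\ne0).\]
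This is supported on values of $h$ in $[-N,N]$.

We split each $\Omega_d$ into classes modulo $d^*$. By \eqref{mass}, an error $O(X^{-w+\eps})$ in the average over each class contributes $O(X^\eps/R)$ to $\widehat\nu$. The zeros of $h$ form a proportion $O(d^*/Y_\tau)$ of each class, so we may restore them at this cost.

If $\alpha$ satisfies the hypothesis of Theorem \ref{weyl} at every $Y_\tau$, then $\widehat\nu(\alpha)\ll X^\eps/R$. Otherwise $\alpha=a/q+\beta$, with $q(1+|\beta|Y_\tau^k)\ll X^{\theta+2w+\eps}$ for all $\tau\in I$. Split further into classes modulo $qd^*$, and compare the sum of $e(\beta h(x))$ on each with the integral of $e(\beta h^k(x))$. The error in the average is
\[\ll qd^*(1+|\beta|Y_\tau^k)/Y_\tau\ll X^{\theta+(B+3)w-1+\eps}=X^{-w+\eps}.\]
Therefore
\[\widehat\nu(\alpha)=\Big(\sum_{d\le R}\prod_p\widetilde\phi_{p,v_p(d)}(a/q)\Big)\int_I\int_{[0,1]^\ell}e(\beta X^k\tau h^k(x))\,dx\,d\gamma(\tau)+O(X^\eps/R).\]
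The term indexed by $d$ vanishes unless $d\mid q^\infty$, and it is at most $K^{\omega(d)}/d$, where $\omega(d)$ counts prime divisors. Extending the sum to all $d$ thus costs at most
\[R^{-1+\eps}\prod_{p\mid q}\Big(1+\frac K{p^\eps-1}\Big)\ll X^\eps/R,\]
and produces $\prod_p\widetilde\phi_p(a/q)\in\Sigma$. Extending the integral to all $\tau>0$ costs $O(X^{-w})$ and, by \eqref{gamma}, produces another element of $\Sigma$. Both factors have modulus at most $1$, and both equal $1$ when $\alpha=0$.

Hence $\Re\widehat\nu\ge-O(X^\eps/R)$ and $\widehat\nu(0)=1+o(1)$. Lemma \ref{vdc} completes the proof. \qed

\section{Degree lowering argument}

Here we show that a system of large rank takes nearly as many values as its size permits. A \emph{system} is a finite family $\cF$ of nonconstant integer polynomials in $\ell$ variables. Put
\[|\cF|=\sum_{f\in\cF}\deg f,\qquad E(\cF)=\sum_{f\in\cF}\deg f\,(\deg f-1).\]
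Fix a box $\mathcal B\subset\R^\ell$ with nonempty interior, let $x$ be uniform on $X\mathcal B\cap\Z^\ell$, and let $X\to\infty$. Write $\Ent$ for Shannon entropy to base $X$, and define the \emph{deficit} of $\cF$ to be $\delta(\cF)=|\cF|-\Ent(\cF(x))$.

\begin{theorem}\label{entropy}
Let $L\ge0$ and $u_1,\dots,u_{2L}\in\Z^\ell$. Suppose that the linear parts of the polynomials $\partial^af$, for $f\in\cF$ and $|a|=\deg f-1$, are linearly independent. Then
\[\delta(\cF)\le(5/9)^LE(\cF)+o(1).\]
\end{theorem}

We use the theorem of Hartshorne and Hirschowitz \cite{HH} that a generic union of lines in $\mathbb P^3$ has maximal rank. In particular, if $jn\le\binom{j+2}3$, then any $n$ forms of degree $j-1$, given on $n$ generic lines, are the restrictions of one form of degree $j-1$ on $\mathbb P^3$. Put
\[n_j=\Big\lfloor\frac{(j+1)(j+2)}6\Big\rfloor,\qquad\text{so that}\qquad jn_j\le\binom{j+2}3,\quad n_j\ge\frac{3(j+1)(j+2)}{20}.\]

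\begin{lemma}\label{interp}
For each $j\ge1$ there are $n_j$ points of $\Z^2$, of size $O(X/\log X)$, with the following property. Among the integer polynomials $Q(w)=\sum_{|a|<j}q_aw^a$ with $q_a\ll X^{j-|a|}$, at most $X^{\binom{j+2}3-jn_j+o(1)}$ take any prescribed values at these points.
\end{lemma}

\begin{proof}
Fix $n_j$ generic affine lines $T\mapsto(T,b_iT+b_i')$ with $b_i,b_i'\in\Z^2$. Let $P=\lfloor X/\log X\rfloor$, and take the points $b_iP+b'_i$. Write each $q_a$ in base $P$ with $j-|a|$ digits, the last of size at most $X^{1+o(1)}$. This expresses $Q(w)$ as $Q^*(P,w)$, where $Q^*(T,w)$ has total degree less than $j$ and coefficients of size at most $X^{1+o(1)}$.

The restriction of $Q^*$ to each line is an integer polynomial in $T$, with coefficients of size at most $X^{1+o(1)}$ and a prescribed value at $T=P$. Its coefficients are determined successively modulo $P$, so there are $X^{o(1)}$ possibilities for it. Once all the restrictions are known, the theorem of Hartshorne and Hirschowitz confines $Q^*$ to an affine space of dimension $\binom{j+2}3-jn_j$.
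\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
We induct on $L$. If $L=0$, the linear members of $\cF$ have independent linear parts, so they contribute $1+o(1)$ each to the entropy. Every other member has $\deg f\le\deg f\,(\deg f-1)$, and the claim follows.

Let $L\ge1$, and let $\cF_j$ consist of the members of degree $j$. Let $\cG_j$ consist of their derivatives of order less than $j$ in the directions $u_1,u_2$. Each $f\in\cF_j$ contributes $j-i+1$ polynomials of degree $i$, for $1\le i\le j$. Thus
\begin{equation}\label{sizes}
|\cG_j|=\frac{(j+1)(j+2)}6|\cF_j|,\qquad E(\cG_j)=\frac{(j+1)(j+2)}{12}E(\cF_j)\le\frac59\,n_jE(\cF_j).
\end{equation}

Fix $j$, and let $y_1,\dots,y_{n_j}$ be the vectors $w_1u_1+w_2u_2$, where $w$ runs over the points of Lemma \ref{interp}. For $f\in\cF_j$, apply that lemma to $f(x+w_1u_1+w_2u_2)$ minus its part of degree $j$ in $w$, which does not depend on $x$. This gives
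\[\Ent\big(\cG_j(x)\mid\cF_j(x+y_1),\dots,\cF_j(x+y_{n_j})\big)\le|\cG_j|-n_j|\cF_j|+o(1).\]
By Taylor's formula, $\cG_{<j}(x)$ determines each $\cF_{<j}(x+y_i)$. Therefore
\[\Ent(\cG_j(x)\mid\cG_{<j}(x))\le\sum_{i\le n_j}\Ent\big(\cF_j(x+y_i)\mid\cF_{<j}(x+y_i)\big)+|\cG_j|-n_j|\cF_j|+o(1).\]
The laws of $x+y_i$ and $x$ differ by $o(1)$ in total variation, and all our variables take $X^{O(1)}$ values. So each summand is $\Ent(\cF_j(x)\mid\cF_{<j}(x))+o(1)$. In terms of deficits,
\[n_j\big(\delta(\cF_{\le j})-\delta(\cF_{<j})\big)\le\delta(\cG_{\le j})-\delta(\cG_{<j})+o(1).\]
Divide by $n_j$ and sum by parts up to the largest degree $J$, reading $1/n_{J+1}$ as $0$:
\[\delta(\cF)\le\sum_{j\le J}\Big(\frac1{n_j}-\frac1{n_{j+1}}\Big)\delta(\cG_{\le j})+o(1).\]
The coefficients are nonnegative, and each $\cG_{\le j}$ satisfies the hypothesis with the directions $u_3,\dots,u_{2L}$. Insert the inductive bound and undo the summation by parts. By \eqref{sizes},
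\[\delta(\cF)\le(5/9)^{L-1}\sum_jE(\cG_j)/n_j+o(1)\le(5/9)^LE(\cF)+o(1).\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{highrank}}

Let $t=\lfloor\log r/(7\log^2k)\rfloor$, which is at least $16$ if $C\ge112$. Put $L=\lceil2(t+2)\log k\rceil$ and $n=t+2L$. Then
\[(5/9)^Lk^{t+2}<1,\qquad\binom{k+n-2}{n-1}\le k^n\le k^{7t\log k}\le r.\]
Fix $u_1,\dots,u_n\in\Z^\ell$ satisfying Lemma \ref{generic}(a) and (b). Write $Uw=w_1u_1+\dots+w_tu_t$ and $\nabla_U=(\partial_{u_1},\dots,\partial_{u_t})$. The polynomials $w\mapsto h(x+Uw)$, for $x\in\Z^\ell$, share one smooth top-degree part. Lemma \ref{largep} therefore applies to all of them, with rank $t$, for $p$ beyond a single $p_0$. In particular all primes above $p_0$ are good. Replacing $h$ by $-h$ if necessary, assume that $h^k$ takes a positive value.

\subsection{Modelling a progression by values of $h$}

\begin{proposition}\label{model}
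There is a smooth probability density $\psi$, supported in $[1/2,2]$, with the following property. Let $z\in\Z^\ell$ and let $W$ be divisible by all primes up to $p_0$. Suppose that $v_p(W)>2v_p(\nabla_Uh(z))$ for each $p\mid W$. Then for large $M$ there is a real function $\nu_M$, supported on $h(\Z^\ell)\cap[M/2,2M]$, such that for all $\alpha$,
\begin{equation}\label{modeleq}
\widehat\nu_M(\alpha)=\sum_{\xi\in W^{-1}\Z}e(\xi h(z))\,\widehat\psi\big(M(\alpha-\xi)\big)+O\big(M^{-t/(16k)}\big).
\end{equation}
Here $\widehat\psi(\lambda)=\int\psi(y)e(\lambda y)\,dy$.
\end{proposition}

\begin{proof}
Put $Y=M^{1/k}$, and choose $x_0\in\R^\ell$ with $h^k(x_0)=1$ and $\partial_{u_1}h^k(x_0)\ne0$.

\emph{A dense family of planes.} Let $\mathcal B$ be a small box around $x_0/W$, and let $\cV$ be the set of distinct polynomials
\[f(w)=h(z+Wx+Uw),\qquad x\in Y\mathcal B\cap\Z^\ell.\]
They lie in a box $\cV^*$ of integer polynomials, in which the top-degree part is fixed and the coefficient of $w^a$ ranges over an interval of length $\asymp Y^{k-|a|}$ for $|a|<k$. As functions of $x$, these coefficients form a system $\cF$ with $E(\cF)\le k^{t+2}$. By Lemma \ref{generic}(b), Theorem \ref{entropy} applies with the directions $u_{t+1},\dots,u_n$. Entropy is at most the logarithm of the number of values, so $|\cV|\ge Y^{|\cF|-1}$ for large $Y$. That is,
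\begin{equation}\label{dense}
|\cV^*|\ll Y|\cV|.
\end{equation}
We know nothing else about $\cV$. We therefore weight each plane so that all planes have the same major arc behaviour.

\emph{The real weight.} For $f\in\cV$ put $F(y)=f(Yy)/M$. On $[-1,1]^t$ this is $C^1$-close to $h^k(x_0+Uy)$. Choose a small $\delta$, then a small $\delta'$, and take $\mathcal B$ small and $Y$ large. For $|y_2|,\dots,|y_t|\le\delta'$ we then have $|\partial_1F|\gg1$ on $|y_1|\le\delta$, and $F$ covers $[1-\delta',1+\delta']$ on $|y_1|\le\delta/2$. Take smooth probability densities $\psi$ supported in that interval and $\chi$ supported in $[-\delta',\delta']^{t-1}$, and set
\[\Psi_f(y)=\psi(F(y))\,|\partial_1F(y)|\,\chi(y_2,\dots,y_t)\,1_{|y_1|\le\delta}.\]
This is smooth and supported in $[-1,1]^t$, and each derivative is bounded uniformly in $f$ and $Y$. A change of variable gives
\begin{equation}\label{realint}
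\int\Psi_f(y)e(\lambda F(y))\,dy=\widehat\psi(\lambda).
\end{equation}

\emph{The arithmetic weight.} Let $W'=\prod_{p\mid W}p^{v_p(W)-v_p(\nabla_Uh(z))}$. For $p\mid W$, Hensel's lemma shows that each $f\in\cV$ maps the uniform measure on $W'\Z_p^t$ to that on $h(z)+W\Z_p$. For $p\nmid W$ let $\varrho_{f,p}$ be given by Lemma \ref{largep}. With $R=Y^{1/4}/W$, put
\[\Omega_f(w)=(W')^t\,1_{W'\mid w}\sum_{\substack{d\le R,\ (d,W)=1\\d\text{ squarefree}}}\ \prod_{p\mid d}\big(\varrho_{f,p}(w)-1\big),\]
and define $\nu_M$ by
\[\widehat\nu_M(\alpha)=\E_{f\in\cV}\,Y^{-t}\sum_{w\in\Z^t}\Omega_f(w)\Psi_f(w/Y)e(\alpha f(w)).\]
The term indexed by $d$ has period $d'=W'd\le Y^{1/4}$ and is bounded by $(W')^t$.

\emph{Major arcs.} Suppose that $\alpha=a/q+\beta$ with $(a,q)=1$, $q\le Y^{1/2}$ and $q|\beta|\le Y^{1/2-k}$. Apply Poisson summation in each class modulo $qd'$. Since $qd'(1+|\beta|M)\le2Y^{3/4}$, integration by parts makes the nonzero frequencies smaller than any power of $Y$. By \eqref{realint}, what remains is $\widehat\psi(M\beta)$ times the mean of $\Omega_f(w)e(af(w)/q)$.

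Only $d\mid q$ contribute to this mean. By Lemma \ref{largep}(b), dropping the condition $d\le R$ changes it by $O(R^{(1-t)/2}Y^\eps)$. The completed sum is a product of local integrals, equal to $1_{q\mid W}e(ah(z)/q)$ by Lemma \ref{largep}(a). Hence
\[\widehat\nu_M(\alpha)=1_{q\mid W}\,e(ah(z)/q)\,\widehat\psi(M\beta)+O(Y^{1-t/8}).\]

\emph{Minor arcs.} Suppose that there is no such $a/q$. Split each term of $\Omega_f$ into classes modulo $d'$. Expand $\Psi_f$ by Fourier inversion, noting that its transform has an integrable majorant independent of $f$. We obtain
\[\widehat\nu_M(\alpha)\ll R\,\sup\ \E_{f\in\cV}\big|\E_we(\alpha f(w)+\lambda\cdot w)\big|.\]
Here $w$ runs over one class modulo $d'$ in $[-Y,Y]^t$, and the supremum is over $d'$, the class and $\lambda\in\R^t$. Apply Cauchy--Schwarz, extend from $\cV$ to $\cV^*$ by \eqref{dense}, and average over the $t$ linear coefficients of $f$. The square of the last expectation is then
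\[\ll Y\Big(\frac{d'}Y\sum_{|j|\le2Y/d'}\min\Big\{1,\frac1{Y^{k-1}\|\alpha d'j\|}\Big\}\Big)^t.\]
By Dirichlet's theorem, some reduced $a/q$ has $q\le Y^{k-1/2}$ and $|qd'\alpha-a|\le Y^{1/2-k}$. Our assumption forces $q>Y^{1/4}$. The standard estimate for such sums bounds the bracket by
\[O\big((q^{-1}+d'/Y+Y^{1-k}+qd'Y^{-k})\log Y\big)=O(Y^{-1/4}\log Y).\]
So $\widehat\nu_M(\alpha)\ll Y^{1-t/8}$.

In both cases the remaining terms of the sum in \eqref{modeleq} are negligible, since $\widehat\psi$ decays rapidly. Finally $1-t/8\le-t/16$.
\end{proof}

\subsection{Completion of the proof}
Let $\mathcal S$ be the set of bad primes. For each $p\le p_0$ choose $z_p\in\Z_p^\ell$ with $\nabla_Uh(z_p)\ne0$, so that $h(z_p)=0$ if $p$ is good and $h(z_p)\ne0$ if $p$ is bad. This is possible. Indeed, the set $\nabla_Uh=0$ meets each translate of the plane in finitely many points, so it has dimension at most $\ell-t$, whereas the simple zeros at a good prime form a $p$-adic manifold of dimension $\ell-1$. Let $W$ be a high power of $\prod_{p\le p_0}p$, and let $z\equiv z_p\pmod{W\Z_p}$ for each $p\le p_0$.

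If $\mathcal S$ is empty, take $\nu_M$ from Proposition \ref{model}. Otherwise $h$ is homogeneous, and we let $\nu_M$ be the average of the functions that the proposition attaches to the points $yz$, for $y\in(\Z/W\Z)^\times$. In either case,
\[\widehat\nu_M(\alpha)=\sum_{\xi\in\Q}G(\xi)\widehat\psi(M(\alpha-\xi))+O(M^{-t/(16k)}),\qquad G(\xi)=\prod_{p\in\mathcal S}\zeta_p(\xi)\prod_{p\notin\mathcal S}1_{W\xi\in\Z_p}.\]
Here $\zeta_p$ is the function of Lemma \ref{sector} with $b=h(z)$ and $\mu=k$, which vanishes unless $W\xi\in\Z_p$.

Take $B$ as in \eqref{params}, except in case (iii), where we take $B=25\log2k$. Let $d$ run over the positive integers composed of primes in $\mathcal S$, and let $a_d$ be proportional to $d^{-2/B}$ with $\sum a_d=1$. If $\mathcal S$ is empty, only $d=1$ occurs. Since $\zeta_p$ is invariant under multiplication by $k$th powers of units, the sum $\sum_da_dG(d^{2k}\xi)$ factors over the primes. By Lemma \ref{sector} it lies in $\Sigma$.

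Put $M_\tau=N\tau/\log^2N$, and define $\nu$ by
\[\widehat\nu(\alpha)=\sum_{d^{2k}\le N^{1/4}}a_d\int_{N^{-1/5}}^{\log N}\widehat\nu_{M_\tau/d^{2k}}(d^{2k}\alpha)\,d\gamma(\tau).\]
This is supported on values of $h$ in $[1,N]$, because $d^{2k}h(x)=h(d^2x)$ for a form. For large $N$ we have $M_\tau\ge N^{3/4}$, so the integrand is
\[\sum_{\xi}G(d^{2k}\xi)\,\widehat\psi(M_\tau(\alpha-\xi))+O(N^{-t/(32k)}).\]
Only $\xi$ with denominator at most $WN^{1/4}$ occur. At most one such $\xi$ lies within $N^{-2/3}$ of $\alpha$, and the others contribute negligibly. For that $\xi$, if it exists, we complete the integral over $\tau$ at a cost $O(N^{-1/10})$. If $\mathcal S$ is nonempty we also complete the sum over $d$, at a cost $O(N^{-1/(5kB)})$. By \eqref{gamma}, the result is a product of two elements of $\Sigma$, and it equals $1$ at $\alpha=0$. Lemma \ref{vdc} now gives
\[D(h(\Z^\ell),N)/N\ll N^{-1/10}+N^{-t/(32k)}+1_{s>0}\,N^{-1/(5kB)},\]
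which proves all three parts. \qed

\section{Proof of Theorem \ref{lower}}

By a \emph{norm form} for $p$ we mean an integer form of degree $n$ in $n$ variables with no nontrivial zero modulo $p$. The norm from $\F_{p^n}$ provides one.

\subsection{Forms in many variables}
We adapt the power-sum counterexamples to Artin's conjecture due to Arkhipov and Karatsuba \cite{AK} and to Lewis and Montgomery \cite{LM}. For a large prime $p$, put
\[M=\lceil5K\log p\rceil,\qquad k=M(2M+1)(p-1)^2.\]
Then $2M<p$ and $\ell\le k^{K\log k}<p^M$. Let $S_j=\sum_ix_i^{(p-1)j}$, and let $x\in\Z_p^\ell$ be primitive.

Suppose that $J\subseteq\{1,\dots,2M\}$ has $M$ elements. The matrix $\big(\binom ji\big)_{j\in J,\,0\le i<M}$ is invertible modulo $p$. So there are $b_j\in\Z_p$ with $\sum_{j\in J}b_jy^j\equiv1\pmod{(y-1)^M}$. Modulo $p^M$, the sum $\sum_{j\in J}b_jS_j(x)$ counts the unit coordinates of $x$, and hence is nonzero. Thus fewer than $M$ of $S_1(x),\dots,S_{2M}(x)$ are divisible by $p^M$. It follows that one of the $M$ products $S_j(x)S_{2M+1-j}(x)$ has valuation less than $2M$.

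Substitute these products into a norm form for $p$, and raise the result to the power $p-1$. We get a form $h_0$ of degree $k$ whose values at primitive vectors lie in
\[\bigcup_{0\le i<2M}p^{M(p-1)i}(1+p\Z_p).\]
The same holds for any form $h\equiv h_0\pmod{p^k}$, so $p$ is bad for $h$.

Choose the coefficients of $h$ in two stages. First make its restriction to $x_1,x_2,x_3$ smooth. By Proposition \ref{finite}, this supplies a simple zero at all but finitely many primes. At each remaining prime other than $p$, make the coefficients of $x_4^k$ and $x_4^{k-1}x_5$ congruent to $0$ and $1$, which also supplies a simple zero. These congruences define a Zariski dense set of forms with the given ternary restriction, so we may take $h$ smooth. Then $s(h)=1$.

Every nonzero value of $h$ lies in some $p^v(1+p\Z_p)$, with $v$ in one of at most $2M$ classes modulo $k$. Take the integers whose base-$p$ digits in all these positions belong to $\{0,2,\dots,p-3\}$. No two such digits differ by $1$ modulo $p$, so no two such integers differ by a nonzero value of $h$. Each restricted digit retains a proportion at least $1/3$. Hence
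\[D(h(\Z^\ell),N)\gg N^{1-2M\log3/(k\log p)}\ge N^{1-12K/k}.\]

\subsection{Polynomials with many bad primes}
Let $\ell\ge3$ and $n=2^\ell$. Label the first $n$ primes as $p_a$, for $a\in\{0,1\}^\ell$. Let $\Pi$ be their product and $M=2\ell\max p_a$. Choose $\ell$ maximal with $(\ell+1)M<k$, so that $k\asymp\ell^32^\ell$. Put
\[L_{j,i}=x_j\prod_{a:\,a_j\ne i}p_a-1\qquad(1\le j\le\ell,\ i\in\{0,1\}).\]
With $\mathcal N_a$ a norm form for $p_a$ in $\ell$ variables, let
\[h=\sum_a\frac\Pi{p_a}\,\mathcal N_a(L_{1,a_1},\dots,L_{\ell,a_\ell})^{p_a-1}\prod_jL_{j,1-a_j}^M+\Pi\sum_jx_j^{k-2M}(L_{j,0}L_{j,1})^M.\]
The top-degree part is diagonal and smooth. The common zero of $L_{1,a_1},\dots,L_{\ell,a_\ell}$ is a zero of $h$, and it is integral at $p_a$ and at all primes not dividing $\Pi$. So $h$ is intersective. By \cite[Corollary 2.10]{DR}, an intersective Deligne polynomial in at least three variables is strongly Deligne.

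Fix $x\in\Z^\ell$ and $p=p_a$, and put $i_p=\min_jv_p(L_{j,a_j}(x))$ and $\mu_p=\ell(p-1)$. Each $L_{j,1-a_j}(x)$ is $-1$ modulo $p$, and every summand other than the one indexed by $a$ is divisible by $p^{Mi_p+1}$. Therefore
\begin{equation}\label{digits}
(p/\Pi)h(x)\in p^{\mu_pi_p}(1+p\Z_p).
\end{equation}

We now use a construction of Alon, described in \cite{Le}. Let $\mathcal D$ consist of the vectors $(y_p)_{p\mid\Pi}$ with $0\le y_p\le p-2$ whose sum lies in the most popular class modulo $n+1$. It has density at least $(n+1)^{-2}$ in $\prod_p\F_p$, and it has no nonzero difference in $\{0,1\}^n$.

Put $\Lambda=\prod_pp^{\mu_p}$. Let $A$ consist of those $y\in[1,\Lambda^J]$ such that, for each $0\le i<J$, the $p$-adic digits of $(p/\Pi)y$ in position $\mu_pi$ form a vector of $\mathcal D$. If two elements of $A$ differed by $h(x)$, then $i=\min_pi_p$ would be less than $J$. By \eqref{digits}, their $i$th vectors would differ by a nonzero element of $\{0,1\}^n$, which is impossible.

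The density of $A$ is at least $(n+1)^{-2J}$. Since $\log\Lambda\gg\ell^34^\ell$, the saving is at most $2\log(n+1)/\log\Lambda\ll(\log k)^4/k^2$, with an absolute implied constant. \qed

\section{Exponential sum estimates}\label{expsec}

It remains to prove Theorem \ref{weyl}. We may assume that $Y$ is large. Put $u=w+\kappa$, so that $ku\le1/2$ by \eqref{cond}, and let $T=\lfloor Y^{1-w}/d\rfloor\gg Y^{1-u}$. Choose $v\in\Z^\ell$ as in Lemma \ref{generic}(c), with $h^k(v)\ne0$, and write
\[h(x+yv)=\sum_{i=0}^kg_i(x)y^{k-i},\qquad\deg g_i\le i.\]
Let $x$ be uniform on the given class modulo $d$ in $[1,Y]^\ell$. Following Vinogradov, we shift $x$ by $dyv$ for $1\le y\le T$, and find
\begin{equation}\label{shift}
|\E_xe(\alpha h(x))|\le\E_x|S(\lambda(x))|+O(Y^{-w}),
\end{equation}
where $S(\lambda)=\E_{y\le T}\,e(\lambda_1y+\dots+\lambda_ky^k)$ and $\lambda_j(x)=\alpha d^jg_{k-j}(x)$.

\subsection{Small degree}
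If $k\le7$, then $m=1$ and $2^{k-1}\le(k+1)^2$. Let $H=Y^{\theta-2ku}$, so that $Y^{2^{k-1}w}\le H\ll T$. Choose a reduced $a/q$ with $q\le T^k/H$ and $|q\alpha d^kh^k(v)-a|\le H/T^k$. If $q\le H$, the integer $qd^k|h^k(v)|$ contradicts the hypothesis on $\alpha$. So $q>H$, and Weyl's inequality \cite[Lemma 2.4]{Vau} gives $S(\lambda(x))\ll Y^\eps H^{-2^{1-k}}\le Y^{-w+\eps}$.

From now on $k\ge8$ and $2\le m\le k/4$.

\subsection{Large values of Weyl sums}
The main conjecture in Vinogradov's mean value theorem, proved in \cite{BDG,Woo}, states that
\[\int_{[0,1)^k}|S|^{k(k+1)}\ll T^{-k(k+1)/2+\eps}.\]
Divide $[0,1)^k$ into cells with sides $T^{-1},\dots,T^{-k}$. Call a cell \emph{large} if $|S|\ge Y^{-w}$ somewhere in it. By the trivial derivative bounds, $|S|\ge Y^{-w}/2$ on a proportion $\gg Y^{-kw}$ of a large cell. So there are $O(Y^{k(k+2)w+\eps})$ large cells. By \eqref{shift}, it suffices to show that $\lambda(x)$ lies in one of them, modulo $1$, with probability $O(Y^{-w+\eps})$.

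Write $\alpha=a/q+\beta$ with $(a,q)=1$, $q\le Y^{k/2}$ and $q|\beta|\le Y^{-k/2}$. Put
\[q_1=\frac q{(q,d^k)},\qquad\Delta=\frac Y{\max\{1,|\beta|Y^{k-kw}\}}.\]
The hypothesis on $\alpha$ gives $q\max\{1,|\beta|Y^k\}>Y^\theta$, and hence
\begin{equation}\label{ratio}
\Delta/q_1\le Y^{1-\theta+ku}.
\end{equation}

Suppose that $\lambda(x)$ and $\lambda(x')$ share a cell, and let $1\le i\le m$. The integer $b_i=d^{k-i}(g_i(x)-g_i(x'))$ is $o(Y^{k/2})$, and $\|\alpha b_i\|\le T^{i-k}=o(Y^{-k/2})$. Thus $\|ab_i/q\|<1/q$, so $q\mid b_i$ and $|\beta b_i|\le T^{i-k}$. Together with the trivial bound $g_i\ll Y^i$, this shows that
\begin{equation}\label{close}
g_i(x)\equiv g_i(x')\pmod{q_1},\qquad g_i(x)-g_i(x')\ll Y^{i-1}\Delta\qquad(1\le i\le m).
\end{equation}

\subsection{Control of the Jacobian}
After relabelling the variables, the Jacobian $J$ of $g=(g_1,\dots,g_m)$ with respect to $x_1,\dots,x_m$ has degree exactly $n=m(m-1)/2$. Perturb the first $m$ coordinates of $x$ by independent uniform vectors $y_\infty\in[0,\Delta]^m$ and $y_p\in(q_1\Z_p)^m$, for $p\mid q_1$. Call the outcome \emph{regular} if
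\[|J(x+y_\infty)|\ge Y^{n-nu}\qquad\text{and}\qquad\prod_{p\mid q_1}|J(x+y_p)|_p\ge Y^{-nu}.\]

We claim that irregular outcomes have probability $O(Y^{-w+\eps})$. Fix the perturbations, and fix $v'\in\Z^\ell$ at which the top-degree part of $J$ is nonzero. The possible $x$ are covered by $O((Y/d)^{\ell-1})$ progressions $x_0+djv'$ with $j\ll Y/d$. On each, every perturbed Jacobian is a polynomial in $j$ of degree $n$, whose leading coefficient is a fixed nonzero integer times $d^n$.

If the real condition fails, then $j$ is within $O(Y^{1-u}/d)$ of one of $n$ complex roots, which is acceptable. If the $p$-adic condition fails, there is an integer $f\mid q_1^\infty$, with $Y^{nu}<f\le q_1Y^{nu}$, such that $J(x+y_p)\in f\Z_p$ for all $p\mid q_1$. There are $O(Y^\eps)$ such $f$. At each prime dividing $f$, the integer $j$ must be close to one of the $n$ roots in $\overline{\Q}_p$. This confines $j$ to at most $n^{\omega(f)}$ classes to a modulus $\gg f^{1/n}/d\ge Y^w$, and the claim follows.

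\subsection{Completion of the proof}
Fix a cell, and condition on $x_{m+1},\dots,x_\ell$. The perturbed points define a random element of $\R^m\times\prod_{p\mid q_1}\Z_p^m$, whose density is
\[\ll(d/Y)^m(q_1/\Delta)^m(1+\Delta/q_1)^m.\]
Here the last factor bounds the number of integer vectors that can be perturbed to a given element. If $\lambda(x)$ lies in the cell, then by \eqref{close} the map $g$ sends this element into a fixed set of measure $O(Y^n(\Delta/q_1)^m)$.

Over each of the fields involved, B\'ezout's theorem shows that a point has at most $m!$ preimages under $g$ at which $J\ne0$. By the real and $p$-adic change of variables formulas, the regular part of the preimage of our set has measure
\[\ll(m!)^{1+\omega(q_1)}Y^{2nu}(\Delta/q_1)^m.\]
Using \eqref{ratio} and \eqref{cond}, the probability that the outcome is regular and $\lambda(x)$ lies in the cell is therefore
\[\ll Y^{m(m-1)u+m\kappa-m(\theta-ku)+\eps}\le Y^{-m(\theta-2ku)+\eps}\le Y^{-(k+1)^2w+\eps}.\]
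Sum over the $O(Y^{k(k+2)w+\eps})$ large cells and add the irregular outcomes. The total is $O(Y^{-w+\eps})$, as required. \qed

\begin{thebibliography}{99}
\small
\bibitem{Ada} C. F. E. Adajar et al., \emph{Extensions of the Furstenberg--S\'ark\"ozy theorem via the arithmetic level-$d$ inequality}, arXiv:2605.16216.
\bibitem{AK} G. I. Arkhipov, A. A. Karatsuba, \emph{Local representation of zero by a form}, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981), 948--961.
\bibitem{Birch} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A 265 (1962), 245--263.
\bibitem{BDG} J. Bourgain, C. Demeter, L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016), 633--682.
\bibitem{Del} P. Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974), 273--307.
\bibitem{DW} Y. Diao, L. Wurzinger, \emph{Forms and polynomial covers in many variables}, arXiv:2611.33114.
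\bibitem{DR} J. R. Doyle, A. Rice, \emph{Multivariate polynomial values in difference sets}, Discrete Analysis 2021:11.
\bibitem{FL} S. Fan, A. Lott, \emph{The optimal van der Corput property for squares}, arXiv:2610.07765.
\bibitem{FLMMR} S. Fan, A. Lott, \'A. Magyar, M. Matolcsi, I. Z. Ruzsa, \emph{On the van der Corput property for cubes}, arXiv:2611.05267.
\bibitem{Fur} H. Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. 31 (1977), 204--256.
\bibitem{Green} B. Green, \emph{On S\'ark\"ozy's theorem for shifted primes}, J. Amer. Math. Soc. 37 (2024), 1121--1201.
\bibitem{GS} B. Green, M. Sawhney, \emph{New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.
\bibitem{HH} R. Hartshorne, A. Hirschowitz, \emph{Droites en position g\'en\'erale dans l'espace projectif}, Algebraic Geometry (La R\'abida, 1981), Lecture Notes in Math. 961, Springer, 1982, 169--188.
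\bibitem{KMF} T. Kamae, M. Mend\`es France, \emph{Van der Corput's difference theorem}, Israel J. Math. 31 (1978), 335--342.
\bibitem{Le} T. H. L\^e, \emph{Problems and results on intersective sets}, Combinatorial and Additive Number Theory (CANT 2011 and 2012), Springer, 2014.
\bibitem{LM} D. J. Lewis, H. L. Montgomery, \emph{On zeros of $p$-adic forms}, Michigan Math. J. 30 (1983), 83--87.
\bibitem{OAI1} OpenAI, \emph{A power saving for square-difference-free sets}, preprint (September 2026), github.com/openai/math.
\bibitem{OAI2} OpenAI, \emph{A power saving for intersective polynomial differences with an exponent depending only on the degree}, preprint (October 2026), github.com/openai/math.
\bibitem{Ruz} I. Z. Ruzsa, \emph{Difference sets without squares}, Period. Math. Hungar. 15 (1984), 205--209.
\bibitem{Sar} A. S\'ark\"ozy, \emph{On difference sets of sequences of integers I}, Acta Math. Acad. Sci. Hungar. 31 (1978), 125--149.
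\bibitem{Vau} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, second edition, Cambridge University Press, 1997.
\bibitem{Woo} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. 118 (2019), 942--1016.
\end{thebibliography}

\end{document}
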